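\documentclass[a4paper,12pt,oneside]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,amsopn}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem*{Di}{Discussion}
\newtheorem*{Ex}{Example}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Cal}{\mathcal}
\newcommand{\fr}{\mathfrak}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\SU}{\mathit{SU}}
\newcommand{\VN}{\mathit{VN}}
\newcommand{\UC}{\mathit{UCB}(\widehat G)}
\newcommand{\squ}{\mathbin{\square}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Fourier algebras]{Arens products for Fourier algebras\\[2mm]
and amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier algebra $A(G)$ of a locally compact group is strongly
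Arens irregular if and only if $G$ is amenable, and that the centre of $\UC'$ is
the reduced Fourier--Stieltjes algebra for every $G$. If $G$ has no open abelian
subgroup, we determine the centre of $A(G)''$ also in the non-amenable case and
show that every multiplier of $A(G)$ is completely bounded, with the same norm.
The main tool is a construction of approximate matrix units in $\VN(G)$ from
group elements close to the identity.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}\label{Intro}
The multiplication of a Banach algebra $A$ is carried over to $A''$ in three
steps. In the notation of \cite{LN} and \cite{L4}, these are
\begin{align*}
\langle T\cdot u,\,v\rangle&=\langle T,\,uv\rangle
   &&(T\in A',\ u,v\in A),\\
\langle\fr n\odot T,\,u\rangle&=\langle\fr n,\,T\cdot u\rangle
   &&(\fr n\in A''),\\
\langle\fr m\squ\fr n,\,T\rangle&=\langle\fr m,\,\fr n\odot T\rangle
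   &&(\fr m\in A'').
\end{align*}
The (first) \emph{Arens product} $\fr m\squ\fr n$ is w*-continuous in $\fr m$.
Those $\fr m$ for which it is also w*-continuous in $\fr n$ form the
\emph{topological centre} $Z_t(A'')$. For commutative $A$ this is just the centre
of $A''$. It contains $A$, and $A$ is \emph{strongly Arens irregular} if it
contains nothing else.

For convolution on a locally compact group $G$ the topological centres are known:
they reduce to the algebra itself, both for $L^1(G)$ (\cite{LL}) and for $M(G)$
(\cite{LN}). Losert \cite{L4} has recently shown how this breaks down for
generalized convolutions. On a Ch\'ebli--Trim\`eche hypergroup the measure algebra
is never strongly Arens irregular, because an ideal of its bidual has a
non-trivial annihilator, while for the $L^1$-algebra the answer depends on the
hypergroup. Here we treat the generalized convolution that is dual to that of $G$,
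namely the pointwise product of the \emph{Fourier algebra} $A(G)$. For abelian
$G$ one has $A(G)\cong L^1(\widehat G)$.

The centre problem for $A(G)$ goes back to Cecchini and Zappa \cite{CZ} and to Lau
and Losert \cite{LL1}. It asks whether $A(G)$ is strongly Arens irregular for
amenable $G$, and whether the centre of the quotient $\UC'$ of $A(G)''$ is the
Fourier--Stieltjes algebra (the Cecchini--Zappa conjecture). Beyond the abelian
case, strong Arens irregularity was proved for discrete amenable groups and for
second countable amenable groups whose closed commutator subgroup is not open
(\cite{LL1}, see also \cite{H2}), for countably infinite products of non-trivial
metrizable compact groups (\cite{LL2}), for compact groups whose weight has
uncountable cofinality (\cite{FNS}), and for compact connected groups of infinite
dual rank (\cite{FG}). In the last three cases certain amenable direct factors
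are allowed. In the other direction, it fails for discrete groups containing a
non-abelian free group (\cite{L2}). A recent account is given in \cite{FG}.

\begin{Ex} $G=\SU(n)$, $n\ge2$.\\
Here $A(G)$ is an $l^1$-sum of spaces of matrices with the trace norm, and its
product comes from the decomposition of tensor products. The group has no
non-trivial one-dimensional representations and no proper direct factors, and none
of the results above applies. Losert announced that $A(\SU(2))$ is strongly Arens
irregular and that $A(\SU(3))$ is not. The second statement has been quoted as a
counterexample to the conjecture (e.g.\ in \cite{N1}). To our knowledge no proof
of it has appeared, and \cite{FG} lists this case as undecided. Our result
confirms the first statement and \emph{contradicts} the second (see also
Remark~\ref{Rcomp}).
\end{Ex}

Our main result, Theorem~\ref{Tmain}, holds for all locally compact groups:
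\begin{center}
\emph{$A(G)$ is strongly Arens irregular if and only if $G$ is amenable.}
\end{center}
Corollary~\ref{Cucb} proves the Cecchini--Zappa conjecture, in a form that needs
no amenability. In the non-amenable case the obstruction is an annihilator, as in
\cite{L2} and \cite{L4}, and we show that it is always present
(Proposition~\ref{Pann}).

Most of the work concerns groups \emph{without an open abelian subgroup}. These
include all groups with non-abelian identity component, all compact groups that
are not virtually abelian, and groups like $\SL(n,\mathbb Q_p)$, $n\ge2$. For
them Theorem~\ref{Tcentre} describes $Z_t(A(G)'')$ in terms of the multiplier
norm, and Theorem~\ref{Tcb} says that every multiplier of $A(G)$ is completely
bounded, with the same norm. In particular, multipliers are completely bounded
on every connected group. This was known for amenable groups, for bi-invariant
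functions on semisimple groups (\cite{CH}), and, by work of Losert \cite{L3}, for
$\SL(2,\R)$ and the connected groups with finite centre locally isomorphic to it.

We follow the factorization method of Neufang (\cite{N}, see also
\cite{LN}\,Lemma\,3): one looks for a single $T$ such that the elements
$\fr n\odot T$ fill a large set. For Fourier algebras such $T$ have so far been
built from special families of irreducible representations. We use instead
functions concentrated near finitely many points of $G$. If no neighbourhood of
the identity is commutative, then arbitrarily small neighbourhoods carry
approximate matrix units of any size. This lets $T$ act on such functions like an
arbitrary matrix, and $T$ can imitate many different matrices at different
scales. The construction, given in Section~\ref{Proofs}, uses no structure theory
of locally compact groups.

\medskip\noindent
{\bf Some basics} (see \cite{E} for $A(G)$ and \cite{S} for von Neumann algebras).
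$G$ is a locally compact group with identity $e$, and ``neighbourhood'' means open
neighbourhood of $e$. We write $\kappa$ for the least cardinality of a base of
neighbourhoods, $c_B$ for the indicator function of a set $B$, and
$L^2(B)=c_BL^2(G)$. The left regular representation $\lambda$ on $L^2(G)$
generates the von Neumann algebra $\VN(G)$, which is the commutant of the right
translations. $A(G)$ consists of the functions
$\omega_{\xi,\eta}(s)=(\lambda(s)\xi\,|\,\eta)$ with $\xi,\eta\in L^2(G)$, and
$A(G)'=\VN(G)$ by $\langle T,\omega_{\xi,\eta}\rangle=(T\xi\,|\,\eta)$. Every
$u\in A(G)$ has such a representation with $\|u\|=\|\xi\|\,\|\eta\|$, and normal
states have the form $\omega_{\eta,\eta}$. As a predual of a von Neumann algebra,
$A(G)$ is weakly sequentially complete. The functions of compact support are
dense in $A(G)$, and on a given compact set some element of $A(G)$ is identically
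$1$. Points are sets of synthesis: if $u(s)=0$, then $u$ is a limit of elements
of $A(G)$ vanishing near $s$.

$MA(G)$ is the algebra of \emph{multipliers}, i.e.\ of functions $u$ with
$uA(G)\subseteq A(G)$, normed by $\|u\|_M=\sup\{\|uv\|:\|v\|\le1\}$. Multipliers
are continuous, $\|u\|_\infty\le\|u\|_M$, and $T\cdot u$ is defined for them as
above. We write $A_M(G)\subseteq C_0(G)$ for the closure of $A(G)$ in $MA(G)$ and
\[ j\colon A(G)\to A_M(G) \]
for the inclusion. If $G$ is amenable, $A(G)$ has a bounded approximate identity
(\cite{Le}). If $G$ is not amenable, the norms $\|\cdot\|$ and $\|\cdot\|_M$ are
not equivalent on $A(G)$ (\cite{L1}).

\section{Main results}\label{Main}
Two subsets of the unit ball of $\VN(G)$ will be used. The first is
\[ \Cal C=\{\,S\in\VN(G):\ |\langle S,u\rangle|\le\|u\|_M
   \text{ \ for all }u\in A(G)\,\}, \]
the image under $j'$ of the unit ball of $A_M(G)'$. The second, denoted by
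$\Cal S$, consists of the finite sums
\begin{equation}\label{eS}
S=\sum_{k,l=1}^N a_{kl}\,\bar c_k\,d_l\,\lambda(g_kg_l^{-1}),
\end{equation}
where $g_1,\dots,g_N\in G$ (repetitions allowed), the matrix $a=(a_{kl})$ has
operator norm at most $1$, and $c,d\in\C^N$ have Euclidean norm at most $1$.
Such an $S$ is the product of a row, a matrix and a column, all contractive, so
$\|S\|\le1$. The value
$\langle S,u\rangle=\sum a_{kl}\bar c_kd_l\,u(g_kg_l^{-1})$ makes sense for every
function $u$.

\begin{Pro}\label{Papp}
Assume that $G$ has no open abelian subgroup. Let $S\in\Cal S$, let
$F\subseteq MA(G)$ be finite and $\eps>0$. Then there are $T\in\VN(G)$ and
$v\in A(G)$, both of norm at most $1$, such that
$|\langle T,vu\rangle-\langle S,u\rangle|<\eps$ for all $u\in F$.
\end{Pro}

\begin{Pro}\label{Pfac}
Assume that $G$ has no open abelian subgroup and is covered by at most $\kappa$
compact sets (e.g.\ $G$ is $\sigma$-compact). Then there is $T\in\VN(G)$ with
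$\|T\|\le1$ and
\[ \{\,\fr n\odot T:\ \fr n\in A(G)'',\ \|\fr n\|\le1\,\}=\Cal C\,. \]
\end{Pro}

\noindent
Both are proved in Section~\ref{Proofs}. We first draw the consequences, starting
with three observations valid for every $G$.

\begin{Di}
($\alpha$) For $\fr m\in A(G)''$ put
$\hat{\fr m}(s)=\langle\fr m,\lambda(s)\rangle$. Since
$\lambda(s)\cdot v=v(s)\lambda(s)$, we have $\fr m\squ v=\hat{\fr m}\,v$ whenever
$v$ and $\fr m\squ v$ belong to $A(G)$.

Suppose that $w=j''\fr m$ lies in $A_M(G)$. Evaluating at points gives
$w=\hat{\fr m}$. Moreover, $\fr n\odot T$ is the image under $j'$ of the
functional $u\mapsto\langle\fr n,T\cdot u\rangle$ on $A_M(G)$. Therefore
\begin{equation}\label{eprod}
\langle\fr m\squ\fr n,\,T\rangle=\langle\fr n,\,T\cdot w\rangle
\qquad(\fr n\in A(G)'',\ T\in\VN(G)).
\end{equation}
It follows that $\fr m\in Z_t(A(G)'')$ and $\fr m\squ A(G)\subseteq A(G)$. It also
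follows that $\ker j''$ is contained in the \emph{left annihilator}
$A(G)''_{LA}=\{\fr m:\fr m\squ A(G)''=(0)\}$.

\smallskip\noindent
($\beta$) Let $H$ be an open subgroup. We identify $A(H)$ with $c_HA(G)$.
Multiplication by $c_H$ is a contractive homomorphism of $A(G)$ onto $A(H)$, and
$A_M(H)\subseteq A_M(G)$ isometrically. The dual of this homomorphism identifies
$\VN(H)$ with $\{T:T\cdot c_H=T\}$. The second dual takes $\fr m$ to its
restriction $\fr m_H$ to $\VN(H)$. Being a surjective homomorphism, it maps
$Z_t(A(G)'')$ into $Z_t(A(H)'')$.

\smallskip\noindent
($\gamma$) Let $w$ be a function on $G$ with $w|H\in C_0(H)$ for every
$\sigma$-compact open subgroup $H$. Then $w$ is zero outside one such subgroup.
Indeed, fix one of them, $H_1$. Countably many cosets of $H_1$ generate a
$\sigma$-compact subgroup, and a compact set meets only finitely many cosets.
Hence for each $\eps>0$ the set $\{|w|>\eps\}$ meets only finitely many cosets of
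$H_1$.
\end{Di}

\begin{Thm}\label{Tcentre}
Let $G$ be a locally compact group without an open abelian subgroup. Then
\[ Z_t(A(G)'')=\{\,\fr m\in A(G)'':\ j''\fr m\in A_M(G)\,\},\qquad
   A(G)''_{LA}=\ker j''. \]
\end{Thm}

\noindent
By the theorems of Goldstine and Mazur, this says that the centre consists of the
w*-limits of those bounded nets in $A(G)$ which converge in the multiplier norm.

\begin{proof}
Let $\fr m\in Z_t(A(G)'')$. By ($\alpha$), the first formula will follow once we
show that $j''\fr m\in A_M(G)$.

Assume first that $G$ is covered by at most $\kappa$ compact sets, and take $T$
from Proposition~\ref{Pfac}. The map $\fr n\mapsto\fr n\odot T$ from the unit ball
of $A(G)''$ onto $\Cal C$ is a continuous surjection of compact Hausdorff spaces
(for the w*-topologies), hence a quotient map. Its composition with $\fr m$ is
$\fr n\mapsto\langle\fr m\squ\fr n,T\rangle$, which is continuous. So $\fr m$ is
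w*-continuous on $\Cal C$. Then $j''\fr m=\fr m\circ j'$ is w*-continuous on the
unit ball of $A_M(G)'$, and therefore belongs to $A_M(G)$.

In general, let $\Cal H$ be the family of open subgroups that are covered by at
most $\kappa$ compact sets. Every union of at most $\kappa$ compact sets lies in a
member of $\Cal H$. By ($\beta$), the first case applies to $\fr m_H$ for
$H\in\Cal H$. Thus the image of $\fr m_H$ in $A_M(H)''$ is the function
$\hat{\fr m}|H\in A_M(H)$. By ($\gamma$), $\hat{\fr m}$ vanishes outside some
$H_0\in\Cal H$, and so $\hat{\fr m}\in A_M(G)$.

Let $\varphi\in A_M(G)'$ and $S=j'\varphi$. The space $L^2(H_0)$ has a dense subset
of cardinality at most $\kappa$, and every vector of $L^2(G)$ is carried by a
$\sigma$-compact set. Hence $SL^2(H_0)\subseteq L^2(H)$ for some $H\in\Cal H$
containing $H_0$. As $S$ commutes with right translations, it leaves every
$L^2(Ht)$ invariant. We have
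$c_H\,\omega_{\xi,\eta}=\sum\omega_{c_{Ht}\xi,\,c_{Ht}\eta}$ (sum over the cosets
$Ht$), so this gives $S\cdot c_H=S$, i.e.\ $S\in\VN(H)$. Consequently
\[ \langle j''\fr m,\varphi\rangle=\langle\fr m_H,S\rangle
   =\langle\varphi,\hat{\fr m}\rangle . \]
Thus $j''\fr m=\hat{\fr m}\in A_M(G)$.

Finally, an element $\fr m$ of the left annihilator belongs to $Z_t(A(G)'')$ and
has $\hat{\fr m}=0$. Hence $j''\fr m=0$.
\end{proof}

\begin{Cor}\label{Cloc}
$Z_t(A(G)'')\squ A(G)\subseteq A(G)$ holds for every locally compact group $G$.
\end{Cor}

\begin{proof}
If $G$ has no open abelian subgroup, use Theorem~\ref{Tcentre} and ($\alpha$).
Otherwise let $H$ be such a subgroup and $\fr m\in Z_t(A(G)'')$. By \cite{LL},
$A(H)\cong L^1(\widehat H)$ is strongly Arens irregular, so $\fr m_H\in A(H)$. For
$v\in A(H)$ and $T\in\VN(G)$ we have $T\cdot v\in\VN(H)$, whence
$\fr m\squ v=\fr m_Hv\in A(G)$. Translations are automorphisms of $A(G)$, so their
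second duals preserve the centre. Hence $\fr m\squ v\in A(G)$ also when $v$ is
carried by a coset $sH$. These $v$ span a dense subspace.
\end{proof}

Let $\UC$ be the closed linear span of $\VN(G)\cdot A(G)$. Then $\UC^\perp$ is an
ideal of $A(G)''$ with $A(G)\squ\UC^\perp=(0)$, and the quotient algebra is
$\UC'$. Let $B_r(G)=C_r^*(G)'$ be the reduced Fourier--Stieltjes algebra; it equals
$B(G)$ for amenable $G$. By \cite{LL1}, the formula
$\langle w,T\cdot u\rangle=\langle T,uw\rangle$ embeds $B_r(G)$ into the centre of
$\UC'$.

\begin{Cor}\label{Cucb}
Let $G$ be any locally compact group.
\begin{itemize}
\item[(a)] The centre of $\UC'$ is $B_r(G)$.
\item[(b)] The centre of the algebra of all bounded $A(G)$-module maps on $\VN(G)$
consists of the maps $T\mapsto T\cdot w$ with $w\in MA(G)$.
\end{itemize}
\end{Cor}

\begin{proof}
(a) Let $\fr m\in A(G)''$ be central modulo $\UC^\perp$. Then $u\squ\fr m$ is
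central in $A(G)''$ for $u\in A(G)$. By Corollary~\ref{Cloc},
$(uv)\squ\fr m\in A(G)$ for $u,v\in A(G)$, and by density
$A(G)\squ\fr m\subseteq A(G)$. Let $w\in B_r(G)$ be the restriction of $\fr m$ to
$C^*_r(G)$. Testing against $\lambda(f)$, $f\in L^1(G)$, gives $u\squ\fr m=uw$.
Thus $\langle\fr m,T\cdot u\rangle=\langle T,uw\rangle$.

(b) Let $\Phi$ be central. It commutes with the module maps
$T\mapsto\fr n\odot T$. Hence
$\langle\Phi'u\squ\fr n,T\rangle=\langle\fr n,\Phi(T)\cdot u\rangle$ for
$u\in A(G)$, so that $\Phi'u\in Z_t(A(G)'')$. By Corollary~\ref{Cloc},
$\Phi'(uv)=\Phi'u\squ v\in A(G)$. Therefore $\Phi'$ restricts to a module map of
$A(G)$ into itself, which is multiplication by some $w\in MA(G)$. Conversely, if
$w\in MA(G)$ and $\Psi$ is a module map, then
$\Psi(T\cdot w)\cdot u=\Psi(T)\cdot(wu)$ for all $u\in A(G)$. This implies
$\Psi(T\cdot w)=\Psi(T)\cdot w$.
\end{proof}

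We turn to non-amenable groups. By \cite{L1} there are functions of norm $1$ in
$A(G)$ whose multiplier norms tend to $0$. Their w*-accumulation points lie in
$\ker j''$, but these might all be zero. The point is to find a sequence for which
this does not happen.

\begin{Pro}\label{Pann}
If $G$ is not amenable, then $\ker j''\neq(0)$. In particular, $A(G)''_{LA}$ is
non-trivial.
\end{Pro}

\begin{proof}
Call a sequence $(u_n)$ \emph{negligible} if it is bounded in $A(G)$ and
$\|u_n\|_M\to0$. Suppose that $\ker j''=(0)$. Then every negligible sequence tends
to $0$ weakly. We use two theorems of Akemann on a von Neumann algebra and its
predual (\cite{Ak}\,Th.\,II.7 and II.2):
\begin{itemize}
\item[(A1)] A bounded net tending to $0$ in the strong* topology does so uniformly
on each weakly compact subset of the predual.
\item[(A2)] A bounded subset of the predual is relatively weakly compact if every
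orthogonal sequence of projections tends to $0$ uniformly on it.
\end{itemize}
For $b\in\VN(G)$ define operators $L_b,R_b$ on $A(G)$ by
$\langle x,L_bu\rangle=\langle bx,u\rangle$ and
$\langle x,R_bu\rangle=\langle xb,u\rangle$. Let $D$ be the linear span of
$\lambda(G)$. For $b\in D$ these operators are linear combinations of
translations, hence bounded for $\|\cdot\|_M$.

\smallskip\noindent
(i) \emph{If $(u_n)$ is negligible, $y_n\in\VN(G)$, $\|y_n\|\le1$ and $y_n^*\to0$
strongly, then $\langle y_n,u_n\rangle\to0$.}

Let $z$ be the central projection such that $\VN(G)(1-z)$ is finite and $\VN(G)z$
is properly infinite or zero. In a finite von Neumann algebra the involution is
strongly continuous on bounded sets (\cite{S}\,Th.\,2.5.6). Hence
$\langle y_n(1-z),u_n\rangle\to0$ by (A1). So if (i) fails, we may assume that
$y_n=y_nz$ and $|\langle y_n,u_n\rangle|>2\eps>0$ for all $n$.

Choose $W_1,W_2,\ldots\in\VN(G)z$ with $W_k^*W_l=\delta_{kl}\,z$. Then $W_k^*\to0$
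strongly. Fix $k$, and take contractions $b_\iota\in D$ converging strongly to
$W_k$ (Kaplansky's density theorem). The net $y_nW_k^*(W_k-b_\iota)$, indexed by
the pairs $(n,\iota)$, tends to $0$ strongly because of its last factor. Its
adjoint tends to $0$ strongly because $y_n^*$ does. By (A1) there is a contraction
$b_k\in D$ such that
\[ |\langle y_nW_k^*(W_k-b_k),\,u_n\rangle|<\eps\qquad\text{for all large }n. \]
Among these $n$ choose $n_k\ge k$ with $\|R_{b_k}u_{n_k}\|_M<1/k$. Since
$y_nW_k^*W_k=y_n$, we get
\[ |\langle y_{n_k}W_k^*,\,R_{b_k}u_{n_k}\rangle|>\eps\qquad\text{for all }k. \]
But $(R_{b_k}u_{n_k})$ is negligible and $y_{n_k}W_k^*\to0$ in the strong*
topology. This contradicts (A1).

\smallskip\noindent
(ii) By \cite{L1} there is a negligible sequence with $\|u_n\|=1$. Write
$u_n=\omega_{\xi_n,\eta_n}$ with unit vectors, and choose contractions
$x_n\in\VN(G)$ with $\langle x_n,u_n\rangle=1$, i.e.\ $x_n\xi_n=\eta_n$. The states
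$\psi_n=\omega_{\eta_n,\eta_n}$ satisfy
\begin{equation}\label{epsi}
\langle b,\psi_n\rangle=\langle bx_n,u_n\rangle,\qquad
\|L_bu_n\|^2\le\langle bb^*,\psi_n\rangle\qquad(b\in\VN(G)).
\end{equation}
Let $(p_k)$ be an orthogonal sequence of projections. Then
$\langle p_k,\psi_n\rangle\to0$ for fixed $n$, and (i) gives
$\langle p_{k_i},\psi_{n_i}\rangle\to0$ whenever $k_i,n_i\to\infty$. So the
convergence is uniform in $n$. By (A2) we may pass to a subsequence and assume
that $(\psi_n)$ converges weakly to a state $\omega_{\eta,\eta}$.

Now $(L_bu_n)$ is negligible for \emph{every} $b\in\VN(G)$. Indeed, this is true
for $b\in D$. If a bounded net $(b_\iota)$ in $D$ converges to $b$ in the strong*
topology, then $\sup_n\|L_{b-b_\iota}u_n\|\to0$ by \eqref{epsi} and (A1).

\smallskip\noindent
(iii) Let $X$ be the closed linear span of $\lambda(G)\eta$. The coefficients of
$\lambda$ vanish at infinity and $G$ is not compact, so $X$ is infinite
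dimensional. Hence the direct summand of $\VN(G)$ complementary to the kernel of
the action on $X$ is infinite dimensional. It contains an orthogonal sequence of
non-zero projections $p_k$, and none of them vanishes on $X$. Choose $t_k\in G$
with $p_k\lambda(t_k)^*\eta\ne0$ and put $a_k=\lambda(t_k)p_k$. By \eqref{epsi},
\[ \|L_{a_k}u_n\|\ge\langle\lambda(t_k)p_k\lambda(t_k)^*,\psi_n\rangle
   \longrightarrow\|p_k\lambda(t_k)^*\eta\|^2>0\qquad(n\to\infty). \]
By (ii), we can therefore choose $n_k$ so that the functions
$w_k=L_{a_k}u_{n_k}/\|L_{a_k}u_{n_k}\|$ form a negligible sequence. They have norm
$1$ and satisfy $L_{p_k}w_k=w_k$. So there are contractions $x_k'$ with
$\langle p_kx'_k,w_k\rangle=1$. As $(p_kx_k')^*\to0$ strongly, this contradicts
(i).
\end{proof}

\begin{Thm}\label{Tmain}
For a locally compact group $G$ the following are equivalent.
\begin{itemize}
\item[(a)] $G$ is amenable.
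\item[(b)] $A(G)$ is strongly Arens irregular, i.e.\ $Z_t(A(G)'')=A(G)$.
\item[(c)] $A(G)''_{LA}=(0)$.
\end{itemize}
\end{Thm}

\begin{proof}
The left annihilator lies in $Z_t(A(G)'')$ and meets $A(G)$ only in $0$. So (b)
implies (c). By Proposition~\ref{Pann}, (c) implies (a).

To get from (a) to (b) we combine Corollary~\ref{Cloc} with weak sequential
completeness, as in \cite{LL} and \cite{LL1}. Let $\fr m\in Z_t(A(G)'')$ and let
$(u_\iota)$ be a bounded approximate identity of $A(G)$. Each of its
w*-accumulation points is a right identity of $A(G)''$. Hence
\begin{equation}\label{eai}
\fr m=\text{w*-}\lim\,\fr m\squ u_\iota=\text{w*-}\lim\,\hat{\fr m}\,u_\iota\,,
\end{equation}
where $\hat{\fr m}\,u_\iota\in A(G)$ by Corollary~\ref{Cloc} and ($\alpha$).

If $G$ is $\sigma$-compact, the approximate identity can be taken to be a
sequence. For this, let $v_n\in A(G)$ be $1$ on $K_n$, where the interiors of the
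compact sets $K_n$ increase to $G$, and select $u_n$ with $\|u_nv_n-v_n\|<1/n$.
Then \eqref{eai} and weak sequential completeness give $\fr m\in A(G)$.

For general $G$, this shows that $\hat{\fr m}|H=\fr m_H\in A(H)$ for every
$\sigma$-compact open subgroup $H$. By ($\gamma$), $\hat{\fr m}\in A(G)$, and
\eqref{eai} gives $\fr m=\hat{\fr m}$.
\end{proof}

Our last application concerns multipliers. For $u\in MA(G)$ let
$\|u\|_{cb}\in[\,\|u\|_M,\infty]$ be the completely bounded norm of
$T\mapsto T\cdot u$ on $\VN(G)$. By results of Herz \cite{He} and Bo\.zejko and
Fendler \cite{BF}, $\|u\|_{cb}$ is the supremum of the operator norms of the
matrices $\bigl(a_{kl}\,u(g_kg_l^{-1})\bigr)$, taken over all finite families
$(g_k)$ in $G$ and all contractive matrices $a$. In our notation,
$\|u\|_{cb}=\sup_{S\in\Cal S}|\langle S,u\rangle|$.

\begin{Thm}\label{Tcb}
Assume that $G$ has no open abelian subgroup, or that $G$ is almost connected.
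Then every multiplier $u$ of $A(G)$ is completely bounded and
$\|u\|_{cb}=\|u\|_M$.
\end{Thm}

\begin{proof}
In the first case Proposition~\ref{Papp} gives $|\langle S,u\rangle|\le\|u\|_M$
for all $S\in\Cal S$. An almost connected group with an open abelian subgroup is
virtually abelian, hence amenable. For amenable groups $MA(G)=B(G)$, and both
norms equal that of $B(G)$ (see \cite{DH}).
\end{proof}

\begin{Rem}
De Canni\`ere and Haagerup \cite{DH} showed that $u$ is completely bounded if and
only if $u\otimes1$ is a multiplier of $A(G\times\SU(2))$. In Theorem~\ref{Tcb}
small neighbourhoods of $e$ take over the role of the factor $\SU(2)$. It would
not be enough to assume that $G$ is non-discrete. A non-abelian free group $F$ has
multipliers $u$ that are not completely bounded (\cite{B}), and since
$A(F\times\mathbb T)=l^1(\mathbb Z,A(F))$, the function $u\otimes1$ is such a
multiplier for $F\times\mathbb T$.
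\end{Rem}

\begin{Rem}\label{Rcomp}
In view of the announcement mentioned in the Introduction, we sketch a second
route to Proposition~\ref{Pfac} for $G=\SU(n)$. It is meant as a cross-check and
is not used elsewhere. Let $u=(\sigma(\cdot)\zeta\,|\,\zeta')$, with $\sigma$
finite dimensional and $\|u\|=\|\zeta\|=\|\zeta'\|=1$. Then $\zeta$ and $\zeta'$
define the same state on the commutant of $\sigma$. For irreducible $\pi$, the
commutant of $\sigma\otimes\pi$ has dimension at most $(\dim\sigma)^2$. If
$\dim\pi$ is large and $\xi$ is a random unit vector, concentration of measure
shows that $\zeta\otimes\xi$ and $\zeta'\otimes\xi$ define nearly the same state
on this commutant. Hence a unitary in the algebra generated by $\sigma\otimes\pi$
carries the first vector close to the second. This means that $\|uv\|$ is close to
$1$ for $v=(\pi(\cdot)\xi\,|\,\xi)$. Thus multiplication by $v$ moves a given
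finite dimensional space of trigonometric polynomials almost isometrically to high
frequencies, as a character does on the circle. One then obtains $T$ from the
Hahn--Banach theorem.
\end{Rem}

\begin{Rem}
For non-amenable groups with an open abelian subgroup (e.g.\ discrete ones),
Theorem~\ref{Tmain} and the two Corollaries apply, but we do not know whether the
exact description of the centre in Theorem~\ref{Tcentre} remains valid.
\end{Rem}

\section{Matrix units near the identity}\label{Proofs}
In this section $G$ has \emph{no open abelian subgroup}. In particular, $G$ is not
discrete and $\kappa$ is infinite. We detect large matrix algebras by the failure
of a polynomial identity, a method that goes back to Kaplansky \cite{Ka}.

\begin{Lem}\label{Lperm}
For every neighbourhood $U$ and $n\ge2$ there are $s_1,\dots,s_n\in U$ such that
$s_{\pi(1)}\cdots s_{\pi(n)}\ne s_1\cdots s_n$ for all permutations
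$\pi\ne\mathrm{id}$.
\end{Lem}

\begin{proof}
Otherwise $U\times\dots\times U$ is covered by the finitely many closed sets
$\{s_{\pi(1)}\cdots s_{\pi(n)}=s_1\cdots s_n\}$, $\pi\ne\mathrm{id}$. One of them
has an interior point $(s_1,\dots,s_n)$. Put $w=s_1\cdots s_n$, and choose $i<k$
such that the $k$-th variable precedes the $i$-th one in the permuted product.
Replace $s_i$ by $xs_i$ and $s_k$ by $ys_k$, and write $x^a=axa^{-1}$. The two
products become $x^ay^b\,w$ and $y^{b'}x^{a'}w$, where $a,b,a',b'\in G$ do not
depend on $x,y$. Thus
\[ x^ay^b=y^{b'}x^{a'} \]
for all $x,y$ in some neighbourhood $V$. Taking $y=e$ or $x=e$ gives $x^a=x^{a'}$
and $y^b=y^{b'}$. So any two elements of $aVa^{-1}\cap bVb^{-1}$ commute, and this
set generates an open abelian subgroup, a contradiction.
\end{proof}

Let $\C[G]$ be the group ring of the abstract group $G$, with involution
$s^*=s^{-1}$. We write $\|x\|_2$ for the $l^2$-norm of the coefficients of $x$, and
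extend $\lambda$ linearly to $\C[G]$.

\begin{Lem}\label{Lring}
Let $g_1,\dots,g_N\in G$, let $U$ be a neighbourhood and $\eps>0$. There are
$x,b_1,\dots,b_N\in\C[G]$ with $\supp x\subseteq U$, $\supp b_k\subseteq g_kU$ and
\begin{equation}\label{ering}
\|x\|_2=1,\qquad\|\,b_k^*b_l\,x-\delta_{kl}\,x\,\|_2<\eps\qquad(1\le k,l\le N).
\end{equation}
\end{Lem}

\begin{proof}
On the set of all neighbourhoods take an ultrafilter $\Cal U$ that contains
$\{V:V\subseteq W\}$ for every neighbourhood $W$. Let $G^{\Cal U}$ be the
ultrapower of the abstract group $G$: its elements are the families $(s_V)$ in
$G$, identified if they agree for $\Cal U$-almost all $V$. We regard it as a
discrete group. It contains $G$ (the constant families) and the subgroup
\[ \Gamma=\{\,(s_V):\ \textstyle\lim_{\Cal U}s_V=e\,\}. \]
Let $\tau$ be the canonical trace of $\VN(G^{\Cal U})$, and
$\|y\|_2=\tau(y^*y)^{1/2}$. We identify group elements with the corresponding
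unitaries. Let $L$ be the von Neumann subalgebra generated by $\Gamma$; it is
finite.

Fix an integer $r\ge2$ with $N^2/r<\eps^2$ and put $n=r^2$. Applying
Lemma~\ref{Lperm} in each $V$, we get $\sigma_1,\dots,\sigma_n\in\Gamma$ whose
product differs from all the permuted products. Hence
\[ \sum_\pi\sgn(\pi)\,\sigma_{\pi(1)}\cdots\sigma_{\pi(n)}\neq0\quad\text{in }L. \]
This alternating multilinear expression vanishes identically on an algebra of type
I$_d$ with $d<r$, since such an algebra is spanned over its centre by $d^2<n$
elements. So $L$ has a non-zero direct summand of type II$_1$, or of type I$_d$
with $d\ge r$. In either case there are a projection $p\neq0$ and
$v_1,\dots,v_r$ in $L$ with $v_i^*v_{i'}=\delta_{ii'}\,p$.

As $\sum_iv_iv_i^*\le1$, every $g\in G$ satisfies
\[ \sum_{i,i'=1}^r\|v_i^*\,g\,v_{i'}\|_2^2\le\sum_{i'=1}^r\|g\,v_{i'}\|_2^2
   =r\,\tau(p). \]
Put $b_k=g_kv_{i(k)}$, and average over all choices of
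$i(1),\dots,i(N)\in\{1,\dots,r\}$. For $k\ne l$ the mean of $\|b_k^*b_l\|_2^2$ is
at most $\tau(p)/r$. So for some choice
$\sum_{k\ne l}\|b_k^*b_l\|_2^2\le N^2\tau(p)/r$. Since $b_lp=b_l$ and
$b_k^*b_k=p$, the relations \eqref{ering} hold in $\VN(G^{\Cal U})$ with
$x=\tau(p)^{-1/2}p$.

By Kaplansky's density theorem, $x$ and the $v_i$ are strong* limits of bounded
nets in $\C[\Gamma]$. The inequalities being strict, \eqref{ering} therefore has a
solution with $x\in\C[\Gamma]$ and $b_k\in g_k\,\C[\Gamma]$. It involves finitely
many $\gamma=(\gamma_V)\in\Gamma$. The norms in \eqref{ering} depend only on the
coefficients and on which of finitely many words in these $\gamma$ and the $g_k$
are equal to $e$. For $\Cal U$-almost all $V$, the $\gamma_V$ lie in $U$, and
exactly the same words are equal to $e$ when each $\gamma$ is replaced by
$\gamma_V$. Making this replacement for one such $V$ proves the lemma.
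\end{proof}

We have no control of the operator norms of the $\lambda(b_k)$. A polar
decomposition removes this difficulty.

\begin{Lem}\label{Lvec}
Let $g_1,\dots,g_N\in G$, let $U$ be a neighbourhood and $0<\delta<1$. There are
unit vectors $\xi\in L^2(G)$, $\eta_k\in L^2(g_kU)$ and operators $y_k\in\VN(G)$
such that
\[ \sum_{k=1}^Ny_ky_k^*\le1,\qquad\|y_k^*\eta_k-\xi\|\le\delta
   \qquad(1\le k\le N). \]
\end{Lem}

\begin{proof}
Take a neighbourhood $W$ with $WWW\subseteq U$, and apply Lemma~\ref{Lring} with
$W$ and $\eps=\delta/(2\sqrt N)$. Let $\Sigma$ be the union of the supports of $x$
and all $b_k^*b_lx$. Choose a neighbourhood $W_0\subseteq W$ such that the sets
$sW_0$ ($s\in\Sigma$) are pairwise disjoint, and a unit vector
$\xi_0\in L^2(W_0)$. Then $\|\lambda(y)\xi_0\|=\|y\|_2$ whenever
$\supp y\subseteq\Sigma$. In particular, $\xi=\lambda(x)\xi_0$ is a unit vector.

Consider the row
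$B=(\lambda(b_1),\dots,\lambda(b_N))\colon L^2(G)^N\to L^2(G)$. Let
$\Xi_k\in L^2(G)^N$ have $\xi$ in the $k$-th place and $0$ elsewhere. By
\eqref{ering}, $\|(B^*B-1)\Xi_k\|\le\delta/2$. Since $|\sqrt t-1|\le|t-1|$ for
$t\ge0$, also
\[ \bigl\|\,|B|\,\Xi_k-\Xi_k\bigr\|\le\delta/2\,. \]
Let $B=Y|B|$ be the polar decomposition. Then $Y=(y_1,\dots,y_N)$ has entries in
$\VN(G)$, and $\sum y_ky_k^*=YY^*\le1$. The vector $\eta_k'=B\,\Xi_k$ lies in
$L^2(g_kU)$ and satisfies $Y^*\eta'_k=|B|\,\Xi_k$. Hence
$\|y_k^*\eta_k'-\xi\|\le\delta/2$ and $\bigl|\,\|\eta_k'\|-1\bigr|\le\delta/2$.
Take $\eta_k=\eta_k'/\|\eta_k'\|$.
\end{proof}

\begin{Lem}\label{Leval}
Let $S\in\Cal S$ be given by \eqref{eS}, let $F\subseteq MA(G)$ be finite and
$\eps>0$. There are $\delta\in\,]0,1[$ and a neighbourhood $U$ with the following
property. Suppose that $\xi\in L^2(G)$ and $\eta_k\in L^2(g_kU)$ are unit vectors,
that $E\in\VN(G)$ is a projection, and that $z_k\in\VN(G)$ satisfy
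\[ \sum_{k=1}^Nz_kz_k^*\le E,\qquad\|z_k^*\eta_k-\xi\|\le\delta
   \qquad(1\le k\le N). \]
Then $T_0=\sum_{k,l}a_{kl}\,z_kz_l^*$ is a contraction with $T_0=ET_0E$, and there
is $v\in A(G)$ with $\|v\|\le1$ such that
\[ |\langle T,vu\rangle-\langle S,u\rangle|<\eps\qquad(u\in F) \]
holds for every contraction $T\in\VN(G)$ with $ETE=T_0$.
\end{Lem}

\begin{proof}
Put $\theta=\sqrt{2\delta}$. Its size, which depends only on $N,F,\eps$, will be
fixed at the end. We first choose $U$, given $\theta$. Let $u\in F$ and $s\in G$.
Near $s$, the function $u-u(s)$ agrees with an element of $A(G)$ vanishing at $s$.
Since points are sets of synthesis, it agrees near $s$ with an element of norm at
most $\theta$. The function $\omega_{kl}=\omega_{\eta_l,\eta_k}$ vanishes outside
$g_kUU^{-1}g_l^{-1}$. So for small enough $U$ we have, for any choice of the unit
vectors $\eta_k\in L^2(g_kU)$,
\begin{equation}\label{eloc}
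\|\,u\,\omega_{kl}-u(g_kg_l^{-1})\,\omega_{kl}\|\le\theta
\qquad(u\in F,\ 1\le k,l\le N).
\end{equation}

The row $Z=(z_1,\dots,z_N)$ is a contraction with $EZ=Z$, and $T_0=ZaZ^*$, where
the scalar matrix $a$ acts on $L^2(G)^N$. This gives the assertions about $T_0$.
With $\Xi_k$ as in the previous proof,
$\Re(Z\,\Xi_k\,|\,\eta_k)=\Re(\xi\,|\,z_k^*\eta_k)\ge1-\delta$. Therefore
\[ \|Z\,\Xi_k-\eta_k\|\le\theta,\qquad\|Z^*\eta_k-\Xi_k\|\le\theta . \]
The first inequality implies $\|E\eta_k-\eta_k\|\le\theta$, so
$(T\eta_l\,|\,\eta_k)$ differs from $(T_0\eta_l\,|\,\eta_k)$ by at most $2\theta$.
By the second, $(T_0\eta_l\,|\,\eta_k)$ differs from
$(a\,\Xi_l\,|\,\Xi_k)=a_{kl}$ by at most $2\theta$. Thus
\begin{equation}\label{emat}
|\langle T,\omega_{kl}\rangle-a_{kl}|\le4\theta .
\end{equation}

Put $v_0=\sum\bar c_kd_l\,\omega_{kl}$. This is the coefficient defined by the
vectors $\sum d_l\eta_l$ and $\sum c_k\eta_k$. Comparing $\eta_k$ with $Z\,\Xi_k$,
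we see that both have norm at most $1+\sqrt N\theta$. So
$v=(1+\sqrt N\theta)^{-2}v_0$ has norm at most $1$. From \eqref{eloc},
\eqref{emat} and $\sum|c_k||d_l|\le N$ we obtain
\[ |\langle T,vu\rangle-\langle S,u\rangle|\le
   \bigl((1+\sqrt N\theta)^2-1\bigr)\|u\|_M+N\theta\,(1+4\|u\|_M). \]
For small $\theta$ this is less than $\eps$ for all $u\in F$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{Papp}]
Take $\delta$ and $U$ from Lemma~\ref{Leval}, and then $\xi,\eta_k,y_k$ from
Lemma~\ref{Lvec}. Use $z_k=y_k$, $E=1$ and $T=T_0$.
\end{proof}

For Proposition~\ref{Pfac} we need two more lemmas. The first is the dual form of
the known fact that Herz--Schur multipliers are multipliers (\cite{He}).

\begin{Lem}\label{Ldense}
$\Cal C$ is contained in the w*-closure of $\Cal S$.
\end{Lem}

\begin{proof}
Taking direct sums of matrices shows that $\Cal S$ is absolutely convex. By the
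bipolar theorem it suffices to prove $\|u\|_M\le1$ for every $u\in A(G)$ with
$\sup_{S\in\Cal S}|\langle S,u\rangle|\le1$.

Let $f,\xi,\eta\in C_c(G)$ with $\|\lambda(f)\|\le1$ and $\xi,\eta$ in the unit
ball of $L^2(G)$, and let $\eps>0$. Divide $\supp\xi\cup\supp\eta$ into finitely
many Borel sets $B_k$, with points $g_k\in B_k$, such that
$|u-u(g_kg_l^{-1})|<\eps$ on $B_kB_l^{-1}$. Then
$\langle\lambda(f),u\,\omega_{\xi,\eta}\rangle=(\lambda(uf)\xi\,|\,\eta)$ differs
by at most $\eps\|f\|_1$ from
\[ \sum_{k,l}u(g_kg_l^{-1})\,
   \bigl(\lambda(f)\,c_{B_l}\xi\,\big|\,c_{B_k}\eta\bigr). \]
Write $c_{B_l}\xi=d_l\xi_l$ and $c_{B_k}\eta=c_k\eta_k$, where $d_l,c_k$ are the
norms and $\xi_l,\eta_k$ are unit vectors or zero. The $\xi_l$ are orthogonal, and
so are the $\eta_k$. Hence $a_{kl}=(\lambda(f)\xi_l\,|\,\eta_k)$ defines a
contraction, and the sum equals $\langle S,u\rangle$ for some $S\in\Cal S$. Letting
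$\eps\to0$ and varying $f$, we get $\|u\,\omega_{\xi,\eta}\|\le1$. These
$\omega_{\xi,\eta}$ are dense in the unit ball of $A(G)$.
\end{proof}

The second lemma provides room for $\kappa$ mutually orthogonal copies of the
construction. Projections of a similar kind were used by Chou \cite{Ch} and Hu
\cite{H1} to count invariant means on $\VN(G)$.

\begin{Lem}\label{Lproj}
There is an upward directed set $\Cal Q$ of projections in $\VN(G)$, with supremum
$1$, that has the following property. If $P$ is the supremum of fewer than $\kappa$
members of $\Cal Q$, $g\in G$ and $\delta>0$, then there is a neighbourhood $U$
such that $\|P\eta\|\le\delta$ for all unit vectors $\eta\in L^2(gU)$.
\end{Lem}

\begin{proof}
It is enough to have $P\le\lambda(\mu)$ for a bounded Radon measure $\mu\ge0$ with
$\mu(\{e\})=0$, because then
$\|P\eta\|^2\le\int\omega_{\eta,\eta}\,d\mu\le\mu(gUU^{-1}g^{-1})$.

Let $\kappa=\aleph_0$. Take probability densities $f_n\in L^1(G)$ whose supports
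shrink to $e$. The operator $h=\sum2^{-n}\lambda(f_n)^*\lambda(f_n)$ is positive
and injective, and $h=\lambda(f)$ with $0\le f\in L^1(G)$. Its spectral projections
$Q_n$ for $[\frac1n,\infty[$ increase to $1$ and satisfy $Q_n\le\lambda(nf)$. As
$G$ is not discrete, $\{e\}$ has Haar measure zero. So $\Cal Q=\{Q_n\}$ will do.

Let $\kappa>\aleph_0$. For a compact subgroup $K$ with normalized Haar measure
$\mu_K$, the operator $\lambda(\mu_K)$ is the projection onto the $K$-invariant
vectors. Let $\Cal Q$ consist of these projections for the compact
$G_\delta$-subgroups $K$. Such subgroups are closed under finite intersections.
Every neighbourhood contains one of them: intersect a sequence of symmetric,
relatively compact neighbourhoods $V_n$ with
$\overline{V_{n+1}V_{n+1}}\subseteq V_n$. So $\Cal Q$ is directed and has supremum
$1$. The intersection $C$ of a non-empty family of fewer than $\kappa$ such
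subgroups is infinite. Otherwise $\{e\}$ would be an intersection of fewer than
$\kappa$ open sets, and local compactness would give a base of fewer than $\kappa$
neighbourhoods. Hence $\mu_C(\{e\})=0$, and $P\le\lambda(\mu_C)$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{Pfac}]
For any contraction $T$, the set $\{\fr n\odot T:\|\fr n\|\le1\}$ is w*-compact. It
lies in $\Cal C$, because $\|T\cdot u\|\le\|u\|_M$, and it contains
$v\odot T=T\cdot v$ for $v\in A(G)$, $\|v\|\le1$. By Lemma~\ref{Ldense} it suffices
to find $T$ such that $\Cal S$ lies in the w*-closure of
$\{T\cdot v:\|v\|\le1\}$.

By the covering assumption, the topology of $G$ has a base of cardinality at most
$\kappa$. So $L^2(G)$ and $A(G)$ have dense subsets of cardinality at most
$\kappa$, and the w*-topology of the unit ball of $\VN(G)$ has a base of
cardinality at most $\kappa$. List the members of this base that meet $\Cal S$ as
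$(O_\alpha)_{\alpha<\kappa}$. Choose $S_\alpha\in O_\alpha\cap\Cal S$, a finite set
$F_\alpha\subseteq A(G)$ and $\eps_\alpha>0$ such that $O_\alpha$ contains every
contraction $R$ with $|\langle R-S_\alpha,u\rangle|<\eps_\alpha$ for all
$u\in F_\alpha$.

By transfinite induction we choose projections $Q_\alpha\in\Cal Q$ and
contractions $T_\alpha$. We put
\[ P_\alpha=\sup_{\beta<\alpha}Q_\beta\quad(P_0=0),\qquad
   E_\alpha=P_{\alpha+1}-P_\alpha\,. \]
At stage $\alpha$, write $S_\alpha$ as in \eqref{eS}, and take $\delta$ and $U$
from Lemma~\ref{Leval} for $S_\alpha,F_\alpha,\eps_\alpha$. By Lemma~\ref{Lproj} we
may shrink $U$ so that $\|P_\alpha\eta\|\le\delta/3$ for all unit vectors
$\eta\in L^2(g_kU)$, $1\le k\le N$. Apply Lemma~\ref{Lvec} with this $U$ and with
$\delta/3$ to get $\xi,\eta_k,y_k$. Then choose $Q_\alpha\in\Cal Q$ with
$\|\eta_k-Q_\alpha\eta_k\|\le\delta/3$ for all $k$. It follows that
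$\|\eta_k-E_\alpha\eta_k\|\le2\delta/3$. Hence $z_k=E_\alpha y_k$ satisfy
\[ \sum_kz_kz_k^*\le E_\alpha,\qquad\|z_k^*\eta_k-\xi\|\le\delta . \]
Lemma~\ref{Leval} now gives a contraction $T_\alpha=E_\alpha T_\alpha E_\alpha$ and
a function $v_\alpha$ in the unit ball of $A(G)$, such that
$T\cdot v_\alpha\in O_\alpha$ for every contraction $T$ with
$E_\alpha TE_\alpha=T_\alpha$.

The projections $E_\alpha$ are mutually orthogonal. So
$T=\sum_{\alpha<\kappa}T_\alpha$ converges strongly to a contraction in $\VN(G)$,
and $E_\alpha TE_\alpha=T_\alpha$ for all $\alpha$. Thus $\{T\cdot v:\|v\|\le1\}$
meets every $O_\alpha$, as required.
\end{proof}

\end{document}
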